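\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage[round]{natbib}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled]{algorithm2e}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}

\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Prof}{\mathcal{P}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\grad}{\mathrm{grad}}
\newcommand{\prox}{\mathrm{prox}}
\newcommand{\leap}{\textnormal{\textsc{Leap}}}
\newcommand{\adv}{\textnormal{\textsc{Advance}}}

\title{Trees Are the Only Obstruction to Acceleration in Hadamard Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
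We characterize the Hadamard spaces on which geodesically convex optimization can be accelerated. If complete binary trees of every depth embed in the space with bounded distortion, then the proximal point method is exactly optimal: for every $T$, the normalized minimax error of randomized algorithms that make $T$ proximal queries is $1/(4T)$. Otherwise this error is $O(T^{-1-\delta})$ for some $\delta>0$, with the same constants on all Cartesian powers of the space. On a manifold of the second kind, the faster rate also holds for gradient queries to a smooth objective, globally and with no lower bound on the curvature. The best possible $\delta$ can be arbitrarily small. Our algorithm replaces momentum by a prediction of its own trajectory. When no such prediction is possible, we show that the space carries martingales that travel along geodesics, and we build both the trees and the hard functions from them.
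\end{abstract}

\section{Introduction}

In Euclidean space, gradient descent on a smooth convex function and the proximal point method on a general convex function both have error $O(1/T)$ after $T$ steps. Momentum improves both rates to $O(1/T^2)$ \citep{nesterov1983,guler1992}. The two basic methods keep their rates for geodesically convex functions on curved spaces \citep{zhang2016,bacak2013,bento2017}. Momentum is harder to transfer, because it combines vectors observed at different points.

\citet{zhang2018} asked whether acceleration requires a linear space. They showed that on a manifold of bounded curvature it survives near the minimizer, where the metric is almost Euclidean. Later work enlarged this region at a price that grows with the curvature, and showed that in hyperbolic space such a price must be paid. These results give a sufficient condition and a family of counterexamples. They leave open the following question:
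\begin{center}
\emph{Which property of a space decides whether acceleration is possible in it?}
\end{center}

We answer it for proximal queries in all Hadamard spaces, a class that contains Hadamard manifolds, Hilbert spaces, metric trees and spaces of phylogenetic trees. By acceleration we mean a rate better than $1/T$ that holds at every scale. The deciding property is the absence of deep binary trees. This is the condition by which \citet{bourgain1986} characterized superreflexive Banach spaces. It is invariant under bi-Lipschitz changes of the metric, although curvature and geodesic convexity are not. It also yields a sharp alternative: if for a single $T$ some algorithm improves on the proximal point bound by any amount, then that bound can be improved by a power of $T$.

\subsection{Related work}

After \citet{zhang2018}, accelerated Riemannian methods were developed by \citet{ahn2020}, \citet{martinez2022}, \citet{kim2022} and \citet{martinez2023}. They all assume bounds on the sectional curvature, and their guarantees deteriorate as the curvature or the size of the domain grows. \citet{ck2025} and \citet{han2026} obtain curvature-independent accelerated rates by restricting the objective to be horospherically convex. We keep the full class of geodesically convex objectives.

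\citet{hamilton2021} ruled out acceleration in the hyperbolic plane for a noisy gradient oracle. \citet{cb2022} did so for an exact oracle on a large class of Hadamard manifolds, using exponential ball packings. Further lower bounds appear in \citet{cb2023}. Recently \citet{wu2026} and \citet{criscitiello2026} determined the complexity of the Lipschitz problem in hyperbolic space. Our lower bound concerns the proximal oracle. It needs no smooth structure, symmetry or finite dimension, and it has the exact constant.

Links between algorithms and martingales or uniform convexity are known in normed spaces \citep{srebro2011,guzman2015}. The metric quantity that we use is a weak variant of the Markov convexity of \citet{lnp2009}. \citet{mendel2013} showed that a general metric space can fail to be Markov convex without containing deep trees, and that the distortion of trees need not improve itself. Our geometric argument therefore has to use nonpositive curvature. Martingales in Hadamard spaces were developed by \citet{sturm2002}.

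\subsection{Summary of results}

Our contributions are the following.
\begin{enumerate}
\item We prove a dichotomy for every Hadamard space $\X$. If $\X$ contains binary trees of all depths with bounded distortion, the normalized minimax error after $T$ proximal queries is exactly $1/(4T)$. If it does not, the error is $O(T^{-1-\delta})$ on $\X$ and uniformly on its powers. (Theorem~\ref{thm:main})
\item We give an accelerated algorithm for any geodesic space with convex balls in which Lipschitz paths are predictable. It works with gradient or proximal queries. For strongly convex objectives it needs $O((L/\mu)^{1-\delta}\log(1/\epsilon))$ queries. (Algorithm~\ref{alg:leap}, Theorem~\ref{thm:upper})
\item We show that an unpredictable Hadamard space carries martingales that move along geodesics. As a by-product, if binary trees embed in a Hadamard space with any bounded distortion, they embed with every distortion greater than $\sqrt2$. (Theorem~\ref{thm:martingale}, Lemma~\ref{lem:trees})
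\item We show that no universal $\delta>0$ exists, so the dichotomy cannot be strengthened to one between $1/T$ and $1/T^2$. (Theorem~\ref{thm:small})
\end{enumerate}
All of these are statements about the number of queries. Computation between queries is unrestricted.

\section{Background}

A \emph{geodesic space} is a metric space $(\X,d)$ in which a constant speed shortest path $\tau\mapsto(1-\tau)x\oplus\tau z$, $\tau\in[0,1]$, has been fixed for each pair $x,z$. A set is \emph{g-convex} if it contains these geodesics between its points. A function is \emph{g-convex} if it is convex along them. We write $B(x,r)$ for the closed ball.

A \emph{Hadamard space} is a complete geodesic space that satisfies (H1) below. The other listed facts are standard consequences \citep{sturm2003,bacak2014}. Here $x_\tau$ and $w_\tau$ denote geodesics.
\begin{itemize}
\item[(H1)] $d(y,x_\tau)^2\le(1-\tau)d(y,x_0)^2+\tau d(y,x_1)^2-\tau(1-\tau)d(x_0,x_1)^2$. In particular, if $d(x_0,x_1)\to r$, $d(x_0,y)\to\tau r$ and $d(y,x_1)\to(1-\tau)r$, then $d(y,x_\tau)\to0$.
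\item[(H2)] The function $\tau\mapsto d(x_\tau,w_\tau)$ is convex, and
\[
d(x_\tau,w_\tau)^2\le(1-\tau)d(x_0,w_0)^2+\tau d(x_1,w_1)^2-\tau(1-\tau)\big(d(x_0,x_1)-d(w_0,w_1)\big)^2.
\]
\item[(H3)] In any quadrilateral, the sum of the squared diagonals is at most the sum of the squared sides.
\item[(H4)] The nearest point projection $P$ onto a nonempty closed g-convex set $C$ is well defined and $1$-Lipschitz. For $w\in C$ we have $d(x,w)^2\ge d(x,Px)^2+d(Px,w)^2$. The function $d(\cdot,C)$ is g-convex.
\item[(H5)] A finitely valued random point $z$ has a unique \emph{barycenter} $\bar z$, the minimizer of $\E\,d(\cdot,z)^2$. Every continuous g-convex $\varphi$ satisfies $\varphi(\bar z)\le\E\,\varphi(z)$.
\item[(H6)] A continuous g-convex function on a nonempty bounded closed g-convex set attains its minimum.
\end{itemize}
The power $\X^N$ carries the metric $(\sum_i d(x^i,z^i)^2)^{1/2}$. Such products of Hadamard spaces, with or without weights, are Hadamard spaces.

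\begin{definition}
A map $\phi$ between metric spaces has \emph{distortion at most $C$} if, for some $h>0$ and all $x,z$, we have $h\,d(x,z)/C\le d(\phi(x),\phi(z))\le h\,d(x,z)$. We say that $\X$ \emph{contains trees} if there is a $C$ such that the vertex set of every finite complete binary tree, with its graph metric, maps into $\X$ with distortion at most $C$.
\end{definition}

We use two oracles, each with a parameter $L>0$.
\begin{itemize}
\item Let $\X$ be a Hadamard space and let $f:\X\to(-\infty,\infty]$ be proper, lower semicontinuous and g-convex. The \emph{proximal oracle} answers a query $y$ with the unique minimizer $\bar y=\prox(y)$ of $f+\frac L2d(y,\cdot)^2$ and with $f(\bar y)$. By (H1),
\begin{equation}\label{eq:prox}
f(\bar y)+\tfrac L2d(y,\bar y)^2+\tfrac L2d(\bar y,z)^2\le f(z)+\tfrac L2d(y,z)^2\qquad\text{for all }z.
\end{equation}
The \emph{Moreau envelope} $f_L(y)=f(\bar y)+\frac L2d(y,\bar y)^2$ is finite and, by (H2), g-convex. It has the same minimum value and the same minimizers as $f$.
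\item Let $\X$ be a geodesic space and let $f:\X\to\R$ be g-convex. A \emph{first-order oracle} answers a query $y$ with a function $\Phi_y$ such that
\begin{equation}\label{eq:model}
f(z)\le\Phi_y(z)\le f(z)+\tfrac L2d(y,z)^2\qquad\text{for all }z.
\end{equation}
In particular it reveals $f(y)$. This is a metric form of the model oracles of \citet{devolder2014} and \citet{stonyakin2021}.
\end{itemize}

\begin{lemma}\label{lem:oracles}
On a Hadamard manifold, the value and gradient of a g-convex function with $L$-Lipschitz gradient provide a first-order oracle. On a Hadamard space, the proximal oracle of $f$ provides a first-order oracle for $f_L$.
\end{lemma}
\begin{proof}
In the first case take $\Phi_y(z)=f(y)+\langle\grad f(y),\Exp_y^{-1}(z)\rangle+\frac L2d(y,z)^2$. Smoothness and convexity give the two inequalities in \eqref{eq:model}. In the second case take $\Phi_y(z)=f(\bar y)+\frac L2d(\bar y,z)^2$, which is at least $f_L(z)$. Applying \eqref{eq:prox} at $\bar z=\prox(z)$ and then (H3) gives
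\[
\Phi_y(z)-f_L(z)\le\tfrac L2\big[d(y,\bar z)^2+d(\bar y,z)^2-d(y,\bar y)^2-d(\bar y,\bar z)^2-d(\bar z,z)^2\big]\le\tfrac L2d(y,z)^2.\qedhere
\]
\end{proof}

On a Hadamard manifold it follows that $\grad f_L(y)=-L\,\Exp_y^{-1}(\bar y)$. A proximal query to $f$ is then the same as a value and gradient query to $f_L$. In $\R^n$ the envelopes $f_L$ are exactly the $L$-smooth convex functions.

\begin{definition}
The \emph{normalized minimax error} of a Hadamard space is
\[
\Err_T(\X)=\sup_{x_0\in\X,\ R,L>0}\ \inf_{\mathcal A}\ \sup_f\ \frac{\E f(x_{\mathcal A})-\min f}{LR^2}.
\]
Here $\mathcal A$ ranges over randomized algorithms that make at most $T$ proximal queries anywhere in $\X$ and output an arbitrary point $x_{\mathcal A}$. The function $f$ ranges over proper lower semicontinuous g-convex functions with a minimizer in $B(x_0,R)$.
\end{definition}

Our baseline is the proximal point method $x_t=\prox(x_{t-1})$. In Euclidean space the next bound is due to \citet{taylor2017}. Appendix~\ref{app:ppa} gives a proof that uses only distances.

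\begin{lemma}\label{lem:ppa}
In every Hadamard space, the proximal point method satisfies $f(x_T)-\min f\le LR^2/(4T)$.
\end{lemma}

\section{Proposed algorithm: \textsc{Leap}}

Fix an integer $J$ and let $n=2^J$. A \emph{window} is an interval $I=[a,b]=[k2^j,(k+1)2^j]\subseteq[0,n]$ with $k$ an integer and $1\le j\le J$. The windows have total length $Jn$. An \emph{$h$-path} is a sequence $z_0,\dots,z_n$ in $\X$ with $d(z_{t-1},z_t)\le h$ for all $t$. For a random path $z$, let $z^{(a)}$ be a copy that agrees with $z$ up to time $a$ and is conditionally independent of $z$ given $z_0,\dots,z_a$.

\begin{definition}
The \emph{unpredictability} of $\X$ over $J$ scales is
\[
\pi_J(\X)=\sup\ \frac1{Jnh}\sum_{I=[a,b]}\E\,d\big(z_b,z_b^{(a)}\big),
\]
where the supremum is over all $h>0$ and all random $h$-paths with finite support.
\end{definition}

This section and the next do not need a Hadamard space. They use the following assumptions.
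\begin{assumption}\label{as:1}
$\X$ is a geodesic space whose balls are g-convex.
\end{assumption}
\begin{assumption}\label{as:2}
$J\ge4000$ and $\pi_J(\X)\le10^{-8}$.
\end{assumption}
\begin{assumption}\label{as:3}
$f:\X\to\R$ is g-convex, bounded below, and given by a first-order oracle.
\end{assumption}

Assumption~\ref{as:2} concerns paths with a known law. A minimax argument of the kind used in online learning \citep{abernethy2009} turns it into a guarantee for every path. The proof is in Appendix~\ref{app:predictor}.

\begin{lemma}[A predictor]\label{lem:predictor}
Under Assumption~\ref{as:2}, for each $h>0$ there are maps $y_I=y_I(z_0,\dots,z_a)\in\X$, one for each window $I=[a,b]$, such that every $h$-path satisfies $\sum_Id(y_I,z_b)\le3\cdot10^{-8}Jnh$.
\end{lemma}

Algorithm~\ref{alg:leap} halves the optimality gap by building an $h$-path on which $f$ decreases. It can extend the path by \emph{walking} one step. It can also \emph{jump} over a window, by searching a small ball around the point that the path is predicted to reach. Both moves are recursive calls. A jump is cheap because its ball is small. Attempting one in every window would still cost a factor $J$, so each attempt is made with probability of order $1/J$. We set
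\[
\theta=10^{-3},\qquad\sigma=10^{-4},\qquad p=14/J.
\]

\begin{algorithm}[hbtp]
\caption{$\leap(Q,D,\epsilon)$}\label{alg:leap}
\DontPrintSemicolon
\SetKwInput{KwData}{Parameters}
\KwData{a nonempty g-convex set $Q$ of diameter at most $D$, accuracy $\epsilon>0$}
\eIf{$LD^2\le\epsilon$}{
query any $y\in Q$ and choose $x\in Q$ with $\Phi_y(x)\le\inf_Q\Phi_y+\epsilon/2$\;
query $x$ to learn $f(x)$, and \Return $x$\;
}{
set $h=3D/n$, $\Delta=\epsilon/n$ and $z_0=\leap(Q,D,2\epsilon)$\;
run $\adv([0,n])$ and \Return $z_n$\;
}
\end{algorithm}

\begin{algorithm}[hbtp]
\caption{$\adv(I)$, where $I=[a,b]$ and $\ell=b-a$}\label{alg:advance}
\DontPrintSemicolon
\SetKwInput{KwData}{Parameters}
\KwData{$Q,h,\Delta$ and the path $z_0,\dots,z_a$ of the enclosing call of $\leap$}
\eIf{$\ell=1$}{
(walk) set $x=\leap(Q\cap B(z_a,h),\,2h,\,\Delta)$\;
\eIf{$f(x)\le f(z_a)-2\Delta$}{set $z_b=x$\;}{(halt) end the enclosing call of $\leap$, which returns $z_a$\;}
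}{
set $Q_I=Q\cap B(z_a,\ell h)\cap B(y_I,\sigma\ell h)$ and toss a coin with $\Pr(\text{heads})=p$\;
\If{heads and $Q_I\ne\emptyset$}{
(attempt) set $x=\leap(Q_I,\,2\sigma\ell h,\,\theta\ell\Delta)$\;
\If{$f(x)\le f(z_a)-\ell\Delta$}{(jump) set $z_{a+i}=(1-\frac i\ell)z_a\oplus\frac i\ell x$ for $1\le i\le\ell$, and \Return\;}
}
run $\adv$ on the left half of $I$, then on the right half\;
}
\end{algorithm}

\section{Analysis of the algorithm}

We call $\kappa=LD^2/\epsilon$ the \emph{difficulty} of a call. The call that computes $z_0$, a walk, and an attempt on a window of length $\ell$ have difficulties
\begin{equation}\label{eq:difficulty}
\frac\kappa2,\qquad\frac{36}{n}\,\kappa,\qquad\frac{36\sigma^2\ell}{\theta n}\,\kappa.
\end{equation}
Each lies in $[2^{-J-11}\kappa,\kappa/2]$, so the recursion has bounded depth. We first show that the coins affect only the running time.

\begin{lemma}\label{lem:correct}
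$\leap(Q,D,\epsilon)$ always returns a point $x\in Q$ with $f(x)\le\inf_Qf+\epsilon$.
\end{lemma}
\begin{proof}
For $\kappa\le1$ this follows from \eqref{eq:model}. Otherwise, assume by induction that the recursive calls are correct. If the path is completed, then $f(z_n)\le f(z_0)-n\Delta\le\inf_Qf+\epsilon$. Now consider a walk from a point $z_a$ with $f(z_a)>\inf_Qf+\epsilon$. Choose $x\in Q$ with $f(x)<f(z_a)-\epsilon$. The point $(1-\frac3n)z_a\oplus\frac3nx$ lies in $Q\cap B(z_a,h)$ and has value less than $f(z_a)-3\Delta$, so this walk does not halt. Hence the output is also correct after a halt.
\end{proof}

The next lemma is the source of the acceleration. Walking decreases $f$ twice as fast as a jump is required to. So if the algorithm walks a noticeable part of a window and arrives where predicted, then a jump over that window would have succeeded.

\begin{lemma}[Few steps are walked]\label{lem:walk}
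The expected number of walks in $\adv([0,n])$, not counting those inside recursive calls of $\leap$, is at most $4\theta n$.
\end{lemma}
\begin{proof}
After a halt, extend the path by a constant, so that it is always an $h$-path. Each unit step lies in $J$ windows, which we call its ancestors. If the step is walked, then $\adv$ was called on every ancestor and did not jump over it. Call a window $I=[a,b]$ on which $\adv$ was called
\begin{itemize}
\item \emph{jumpable} if $\inf_{Q_I}f\le f(z_a)-(1+\theta)|I|\Delta$;
\item \emph{sparse} if fewer than $\theta|I|$ of its steps are walked;
\item \emph{bad} if $d(y_I,z_b)>\sigma|I|h$, or if it contains the step at which the algorithm halts.
\end{itemize}
Let $I$ be an ancestor of a walked step, and suppose it is neither sparse nor bad. Then $I$ is covered by successful walks and jumps, so $f(z_b)\le f(z_a)-(1+\theta)|I|\Delta$. Also $z_b\in Q_I$. Hence $I$ is jumpable. It follows that a walked step has a sparse ancestor, or at least $J/2$ bad ancestors, or at least $J/2$ jumpable ancestors. We count the three kinds.

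The maximal sparse windows have disjoint interiors, so they contain at most $\theta n$ walked steps.

By Lemma~\ref{lem:predictor}, the bad windows have total length at most $3\cdot10^{-4}Jn+2n$. Hence at most $(6\cdot10^{-4}+4/J)n\le2\theta n$ steps have $J/2$ or more bad ancestors.

Finally, fix a step. Whether an ancestor is jumpable is determined before its coin is tossed. By Lemma~\ref{lem:correct}, heads at a jumpable ancestor produces a jump. So the probability that the step is walked and has at least $J/2$ jumpable ancestors is at most $(1-p)^{J/2}\le e^{-7}<\theta$.
\end{proof}

\begin{theorem}[Acceleration in predictable spaces]\label{thm:upper}
Under Assumptions~\ref{as:1}--\ref{as:3}, let $\delta=1/(2J)$. For $\epsilon\le LD^2$, the call $\leap(Q,D,\epsilon)$ makes at most $2^{J+12}(LD^2/\epsilon)^{1-\delta}$ queries in expectation. Consequently, with constants that depend only on $J$:
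\begin{enumerate}
\item[(a)] With at most $T$ queries one can find $x\in Q$ with $\E f(x)-\inf_Qf=O(LD^2/T^{1+\delta})$.
\item[(b)] Suppose $f-f(x^*)\ge\frac\mu2d(\cdot,x^*)^2$ with $0<\mu\le L$, as holds for a $\mu$-strongly g-convex function with minimizer $x^*$. Then a known bound $\epsilon_0$ on the optimality gap can be reduced to $\epsilon\le\epsilon_0/2$ with $O((L/\mu)^{1-\delta}\log(\epsilon_0/\epsilon))$ queries in expectation.
\end{enumerate}
\end{theorem}
\begin{proof}
We prove the bound $A\kappa^{1-\delta}$, with $A=2^{J+12}$, for all $\kappa\ge2^{-J-11}$. For $\kappa\le1$ the call makes two queries, and the bound holds. For $\kappa>1$, the induction hypothesis applies to each recursive call, conditionally on the history before it. Each multiplier $c$ of $\kappa$ in \eqref{eq:difficulty} satisfies $c^{1-\delta}\le2^{(J+11)/(2J)}c\le\frac32c$. For each of the $J$ window lengths $\ell$, the expected number of attempts is at most $pn/\ell$. By Lemma~\ref{lem:walk}, the expected number of queries is therefore at most
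\[
\frac32A\kappa^{1-\delta}\Big(\frac12+144\,\theta+\frac{36\,pJ\sigma^2}{\theta}\Big)\le\frac32\cdot0.65\,A\kappa^{1-\delta}\le A\kappa^{1-\delta}.
\]

For (a), the base case gives error $LD^2$, so we may assume that $T$ is large. Make $\lceil2\log_2T\rceil$ independent calls of difficulty $\kappa$, and stop each after $2A\kappa^{1-\delta}$ queries. Return the best of their outputs and the output of the base case. The budget allows $\kappa$ of order $(T/\log T)^{1/(1-\delta)}$. By Markov's inequality the expected error is at most $LD^2(1/\kappa+1/T^2)$. This proves (a), because $1/(1-\delta)>1+\delta$.

For (b), if the gap at $x$ is at most $\epsilon'$, then $x^*\in B(x,\sqrt{2\epsilon'/\mu})$. One call of difficulty $16L/\mu$ on this ball reduces the gap to $\epsilon'/2$.
\end{proof}

\section{Straight martingales in unpredictable spaces}

From now on $\X$ is a Hadamard space. We show that if Assumption~\ref{as:2} fails for every $J$, then it fails in an extreme way.

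A \emph{chain} consists of a finite probability space with positive weights, a filtration $(\F_i)$, and $\F_i$-measurable random points $z_i\in\X$. A chain indexed by a finite interval is extended to $\mathbb Z$ by repeating its first and last terms. The random points form a Hadamard space under $d_2(x,z)=(\E\,d(x,z)^2)^{1/2}$. The $\F_i$-measurable points form a closed g-convex subset $\Y_i$. The projection $P_i$ onto $\Y_i$ takes the barycenter on each atom of $\F_i$.

\begin{definition}\label{def:straight}
$\X$ \emph{has straight martingales} if for all $m\ge1$ and $\eta>0$ there are $h>0$ and a chain with $\F_0$ trivial such that
\begin{equation}\label{eq:straight}
\E\Big[\sum_{0\le i<j\le m}\big(d(z_i,z_j)-(j-i)h\big)^2+\sum_{0\le i<m}d(z_i,P_iz_{i+1})^2\Big]\le\eta h^2.
\end{equation}
\end{definition}

Such a process has almost no drift, and yet it travels a distance of about $mh$. In Hilbert space, a martingale with steps of length $h$ travels only about $\sqrt m\,h$.

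The \emph{profile} of a chain, in a unit $h>0$, is the pair of arrays
\[
u(i,j)=d_2(z_i,z_j)/h,\qquad v(i,j)=d_2(z_j,\Y_i)/h\qquad(i\le j).
\]
Thus $u$ measures displacement and $v$ measures the error of the best prediction. Let $\Prof$ be the set of finite pointwise limits of profiles of chains in $\X$. By choosing a suitable scale and location we can make both arrays linear. The proof is in Appendix~\ref{app:profile}.

\begin{lemma}\label{lem:profile}
If $\liminf_{J\to\infty}\sup_N\pi_J(\X^N)>0$, then for some $\beta\in(0,1]$ the arrays $u(i,j)=j-i$ and $v(i,j)=\beta(j-i)$ form an element of $\Prof$.
\end{lemma}

When $\beta<1$, part of the motion is a predictable drift. An example is a point of $(\text{tree})\times\R$ that follows a random branch while its second coordinate grows steadily. A general space has no such product structure. We remove the drift by projecting the endpoint onto the past.

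\begin{theorem}\label{thm:martingale}
If $\liminf_{J\to\infty}\sup_N\pi_J(\X^N)>0$, then $\X$ has straight martingales.
\end{theorem}
\begin{proof}
Take chains whose profiles converge to the arrays of Lemma~\ref{lem:profile}. For each of them rescale the metric so that the unit is $1$. All limits and $o(1)$ terms refer to this sequence. Fix $m$ and put $x_i=P_iz_m$ for $-1\le i\le m$.

\emph{Removing the drift.} For $-1\le i\le j\le m$ we have
\begin{equation}\label{eq:driftlower}
d_2(x_i,x_j)\ge d_2(x_j,\Y_i)\ge d_2(z_m,\Y_i)-d_2(z_m,x_j)=\beta(j-i)+o(1).
\end{equation}
To prove a matching upper bound, fix $K>m$. For $i\le k\le m$ let $w_{i,k}\in\Y_i$ be the point at fraction $\frac{k-i}{K-i}$ of the geodesic from $z_i$ to $P_iz_K$. By (H1), $z_k$ is within $o(1)$ of the point at the same fraction of the geodesic from $z_i$ to $z_K$. So (H2) gives $d_2(z_k,w_{i,k})\le\beta(k-i)+o(1)$. This equals $d_2(z_k,\Y_i)+o(1)$, and therefore $d_2(w_{i,k},P_iz_k)\to0$ by (H4).

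Let $\tau=\frac{m-j}{K-j}\le\frac{m+1}{K+1}$. Then $w_{i,m}=(1-\tau)w_{i,j}\oplus\tau P_iz_K$ and $w_{j,m}=(1-\tau)z_j\oplus\tau P_jz_K$. Since $P_iz_K\in\Y_j$, (H4) gives
\[
d_2(P_iz_K,P_jz_K)^2\le\beta^2(K-i)^2-\beta^2(K-j)^2+o(1)\le2(m+1)(K+1)+o(1).
\]
Hence, by (H2),
\[
d_2(x_i,x_j)\le d_2(w_{i,j},z_j)+\tau\,d_2(P_iz_K,P_jz_K)+o(1)\le\beta(j-i)+\sqrt{\tfrac{2(m+1)^3}{K+1}}+o(1).
\]
As $K$ is arbitrary, the first two terms of \eqref{eq:driftlower} both tend to $\beta(j-i)$. Taking $j=i+1$ and using (H4), we get $d_2(x_i,P_ix_{i+1})\to0$.

\emph{Fixing the speed.} Let $\xi_i=d(x_{i-1},x_i)$ for $0\le i\le m$, and let $\|\cdot\|$ be the $L^2$ norm of real random variables. We have $\|\xi_i\|\to\beta$ and $\|\xi_i+\xi_{i+1}\|\ge d_2(x_{i-1},x_{i+1})\to2\beta$. The parallelogram law gives $\|\xi_i-\xi_{i+1}\|\to0$. The sum $S=\xi_{i+1}+\dots+\xi_j$ satisfies $0\le d(x_i,x_j)\le S$, so
\[
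\|S-d(x_i,x_j)\|^2\le\|S\|^2-d_2(x_i,x_j)^2\to0.
\]
Let $Z$ be the bracket in \eqref{eq:straight} for the chain $(x_i)$, with $\xi_0$ in place of $h$. We have shown that $\E Z\to0$, while $\E\xi_0^2\to\beta^2>0$. So eventually some atom of $\F_0$ has $\xi_0>0$ and $\E[Z\mid\F_0]\le\eta\xi_0^2$. The variable $\xi_0$ is constant on this atom. Conditioning on the atom does not change $P_i$ for $i\ge0$, and gives \eqref{eq:straight} with $h=\xi_0$.
\end{proof}

\section{The lower bound and the dichotomy}

A convex function of a martingale increases on average. Along a straight martingale it is almost nondecreasing with high probability, as we prove in Appendix~\ref{app:monotone}.

\begin{lemma}\label{lem:monotone}
Suppose $\X$ has straight martingales. For all $m$ and $\eta>0$, after rescaling the metric, there are a chain $z_0,\dots,z_m$ with $\F_0$ trivial and an event $G$ with $\Pr(G)\ge1-\eta$ such that:
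\begin{enumerate}
\item[(a)] On $G$ we have $|d(z_i,z_j)-(j-i)|\le\eta$ for all $0\le i\le j\le m$.
\item[(b)] If $0\le i<m$ and $\varphi:\X\to\R$ is an $\F_i$-measurable random function that is g-convex and $1$-Lipschitz, then $\Pr\big(\varphi(z_{i+1})<\varphi(z_i)-\eta\big)\le\eta$.
\end{enumerate}
\end{lemma}

We fix some notation for this chain. From here on $\eta$ is small in terms of $m$, and $o(1)$ denotes a quantity that tends to $0$ as $\eta\to0$ with $m$ fixed, uniformly in everything else. Let $B=B(z_0,m+1)$. On $G$, let $\gamma:[0,m]\to B$ be the geodesic from $z_0$ to $z_m$. Its speed is $\nu=1+o(1)$, and $d(z_i,\gamma(i))=o(1)$ by (H1). Define the \emph{progress} $s(x)\in[0,m]$ of a point $x$ by letting $\gamma(s(x))$ be its projection onto $\gamma$. By (H4), $s$ is continuous and
\begin{equation}\label{eq:pyth}
d(x,\gamma(t))^2\ge d(x,\gamma(s(x)))^2+\nu^2(t-s(x))^2.
\end{equation}
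Progress cannot be guessed: every $\F_i$-measurable point $y\in B$ satisfies
\begin{equation}\label{eq:blind}
\Pr\big(G\text{ and }s(y)>i+1\big)\le\eta.
\end{equation}
Indeed, if $s(y)>i+1$, then the projection of $y$ onto $\gamma([i,i+1])$ is $\gamma(i+1)$. So $d(y,\gamma(i))^2\ge d(y,\gamma(i+1))^2+\nu^2$, which gives $d(y,z_{i+1})\le d(y,z_i)-\frac1{4m+4}+o(1)$. Now apply (b) to $\varphi=d(y,\cdot)$.

\begin{lemma}\label{lem:trees}
If $\X$ has straight martingales, then for every $C>\sqrt2$ all finite complete binary trees map into $\X$ with distortion at most $C$.
\end{lemma}
\begin{proof}
Fix a depth $H$ and an integer $k\ge2$, and let $m=kH$. Assign to each vertex of depth $i$ a random atom of $\F_{ki}$, by letting the two children of a vertex draw sub-atoms of its atom independently from the conditional law. Map the vertex to the value of $z_{ki}$ on its atom. Every branch has the law of the chain, so (a) holds on all branches with probability $1-o(1)$.

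Consider two branches $z,z'$ that separate at time $a$, and vertices on them at times $t,t'\ge a+k$. Let $\gamma$ and $s$ refer to $z$. Given $\F_a$, the point $y=z'_{t'}$ is independent of $z$. So \eqref{eq:blind} gives $s(y)\le a+1$ with probability $1-o(1)$. In that case $\gamma(a+1)$ is the projection of $y$ onto $\gamma([a+1,m])$. Also $d(y,\gamma(a+1))\ge d(y,z_a)-1-o(1)$. By (H4),
\[
d(z_t,z'_{t'})^2\ge(t-a-1)^2+(t'-a-1)^2-o(1)\ge\tfrac12\big(1-\tfrac1k\big)^2(t+t'-2a)^2-o(1).
\]
The triangle inequality gives $d(z_t,z'_{t'})\le t+t'-2a+o(1)$, and (a) handles vertices on a common branch. For small $\eta$ all these events hold together with positive probability. The distortion is then at most $\sqrt2/(1-1/k)+o(1)$.
\end{proof}

We next build hard functions. A function defined directly from $\gamma$ will not do, since on a manifold a short piece of $\gamma$ determines all of it. Instead we glue pieces, each of which depends on only a prefix of the chain. The use of shifted pieces goes back to \citet{nemirovsky1983}. Each piece is a partial minimum over a convex set, as in \citet{azagra2006} and \citet{wu2026}. Put
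\[
\Lambda=m^3,\qquad\psi(t)=-t+\frac{t^2}{2m^2},\qquad F(x,t)=\psi(t)+\frac\Lambda2d(x,\gamma(t))^2.
\]

\begin{lemma}[Hard functions]\label{lem:hard}
Let $m\ge20$ and let $\eta$ be small. For each outcome $\omega\in G$ there is a continuous g-convex function $f_\omega:B\to\R$ such that:
\begin{enumerate}
\item[(i)] $F(x,s(x))-m^{-2}\le f_\omega(x)\le F(x,t)+m^{-2}$ for all $x\in B$ and $t\in[0,m]$.
\item[(ii)] If $j\le m$, the outcomes $\omega,\omega'\in G$ lie in one atom of $\F_j$, and $x\in B$ has $s_\omega(x)\le j-3$, then $f_\omega=f_{\omega'}$ on a neighborhood of $x$ in $B$.
\end{enumerate}
\end{lemma}
The construction is in Appendix~\ref{app:hard}.

\begin{theorem}[Exact lower bound]\label{thm:lower}
If $\X$ has straight martingales, then $\Err_T(\X)\ge1/(4T)$ for every $T\ge1$.
\end{theorem}
\begin{proof}
Rescaling the metric does not change $\Err_T$. Fix an integer $r\ge10$, and set $m=2Tr$, $L=1/r$, $R=m+1$ and $x_0=z_0$. Extend $f_\omega$ by $+\infty$ outside $B$. By (H6) it has a minimizer in $B$. For $\omega\notin G$ let $f_\omega$ be any admissible function. By averaging over the coins of the algorithm, it suffices to bound the expected error of a deterministic algorithm on the random function $f_\omega$.

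\emph{One query makes progress about $r$.} Let $i+r+6\le m$, let $y\in\X$ be $\F_i$-measurable, and let $\bar y=\prox(y)$. We claim that
\begin{equation}\label{eq:onequery}
\Pr\big(G\text{ and }s(\bar y)>i+r+3\big)\le\eta.
\end{equation}
Consider the $\F_i$-measurable function
\[
g(w)=\min_{x\in B}\Big\{\frac\Lambda2d(x,w)^2+\frac L2d(y,x)^2\Big\}.
\]
It is strongly convex along geodesics with modulus $\mu=(r+1/\Lambda)^{-1}$. This follows from (H1), (H2) and the inequality $\Lambda(a-b)^2+La^2\ge\mu b^2$ for real $a,b$. On $B$ it is Lipschitz with constant $M=2\Lambda(m+1)$, wherever $y$ lies. So $\varphi(w)=\inf_{w'\in B}\{g(w')/M+d(w,w')\}$ is a g-convex $1$-Lipschitz function on $\X$ that equals $g/M$ on $B$. By Lemma~\ref{lem:monotone}(b), on $G$ and outside an event of probability $\eta$, we have $g(\gamma(i+1))\ge g(\gamma(i))-o(1)$.

Assume this inequality. For small $\eta$ the function $g\circ\gamma$ is $\frac1{r+1}$-strongly convex. Its right derivative is therefore nonnegative at $i+1$, and at least $1$ at $t_1=i+r+2$. Since $\psi$ is convex and $\psi'\ge-1$, the function $H=\psi+g\circ\gamma$ satisfies
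\[
H(t)\ge H(t_1)+\frac1{2(r+1)}>\min H+\frac2{m^2}\qquad\text{for }t\ge t_1+1.
\]
On the other hand, $\bar y$ minimizes $f_\omega+\frac L2d(y,\cdot)^2$. So the two inequalities in Lemma~\ref{lem:hard}(i) give
\[
H(s(\bar y))\le f_\omega(\bar y)+\frac L2d(y,\bar y)^2+\frac1{m^2}\le\min H+\frac2{m^2}.
\]
Hence $s(\bar y)<t_1+1$, which proves \eqref{eq:onequery}.

\emph{The answer depends only on a prefix.} Let $j=i+r+6$. Suppose an atom of $\F_j$ contains some $\omega\in G$ with $s_\omega(\bar y)\le j-3$, and let $\omega'\in G$ lie in the same atom. By Lemma~\ref{lem:hard}(ii), the point $\bar y(\omega)$ is a local minimizer of $f_{\omega'}+\frac L2d(y,\cdot)^2$. By convexity it is the global minimizer. So all outcomes of $G$ in this atom give the same answer, both the point and the value. Define the \emph{simulated answer} to be this common answer on such atoms, and an arbitrary constant on the other atoms. It is $\F_j$-measurable. By \eqref{eq:onequery} it agrees with the true answer on $G$, outside an event of probability $\eta$.

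\emph{Conclusion.} Run the algorithm on simulated answers. By induction, its state after $k$ queries is $\F_{k(r+6)}$-measurable. Let $x$ be its output. By \eqref{eq:blind}, with probability at least $1-(T+2)\eta$ the event $G$ holds, the simulated run is the true run, and either $x\notin B$ or $s(x)\le T(r+6)+1$. In the first case $f_\omega(x)=\infty$. In the second, Lemma~\ref{lem:hard}(i) and $\psi'\le-1+1/m$ give
\[
f_\omega(x)-f_\omega(z_m)\ge\psi\big(T(r+6)+1\big)-\psi(m)-2m^{-2}\ge T(r-6)-3.
\]
Letting $\eta\to0$, we obtain $\Err_T(\X)\ge r\,(T(r-6)-3)/(2Tr+1)^2$. This tends to $1/(4T)$ as $r\to\infty$.
\end{proof}

We can now prove the main result.

\begin{theorem}[Dichotomy]\label{thm:main}
Let $\X$ be a Hadamard space.
\begin{enumerate}
\item[(a)] If $\X$ contains trees, then $\Err_T(\X)=1/(4T)$ for every $T\ge1$, and the proximal point method attains this value.
\item[(b)] If $\X$ does not contain trees, then there are $C,\delta>0$ such that $\Err_T(\X^N)\le C\,T^{-1-\delta}$ for all $T,N\ge1$. Moreover, Theorem~\ref{thm:upper} holds on all $\X^N$ with one value of $J$. In particular, when $\X$ is a manifold, its rates hold for gradient queries to $L$-smooth g-convex functions.
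\end{enumerate}
\end{theorem}
\begin{proof}
(a) Embed the tree of depth $n=2^J$ with distortion at most $C$ and scale $h$. Let $z$ be the image of a uniformly random branch. For a window $[a,b]$, the paths $z$ and $z^{(a)}$ separate at time $a$ with probability $1/2$. So $\E\,d(z_b,z_b^{(a)})\ge(b-a)h/C$, and $\pi_J(\X)\ge1/C$ for all $J$. Theorems~\ref{thm:martingale} and~\ref{thm:lower} give the lower bound, and Lemma~\ref{lem:ppa} gives the upper bound.

(b) By Lemma~\ref{lem:trees}, $\X$ does not have straight martingales. By Theorem~\ref{thm:martingale}, one $J$ satisfies Assumption~\ref{as:2} for all $\X^N$. Assumption~\ref{as:1} follows from (H2). Using Lemma~\ref{lem:oracles}, apply Theorem~\ref{thm:upper}(a) to $f_L$ on $Q=B(x_0,R)$. Spend the last query on its output $x$ and return $\prox(x)$, which satisfies $f(\prox(x))\le f_L(x)$. The claim about gradients also follows from Lemma~\ref{lem:oracles}.
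\end{proof}

\paragraph{Examples.}
The hyperbolic plane contains trees, and every nonflat symmetric Hadamard manifold contains a totally geodesic hyperbolic plane. So among symmetric Hadamard manifolds, a class that includes the positive definite matrices, only the linear spaces admit acceleration at all scales.

Without symmetry the answer is different. A doubling space does not contain trees, because the tree of depth $2H$ has $2^H$ leaves at mutual distance at least $2H$. Thus (b) applies to the phylogenetic tree space of \citet{bhv2001} with a fixed number of leaves, and to all its powers. Hilbert space does not contain trees either \citep{bourgain1986}. Thus (b) applies to the plane with a metric $dr^2+\phi(r)^2d\vartheta^2$, where $\phi$ is smooth and convex, $\phi(r)=r$ near $0$, and $\phi'\le2$. This surface is bi-Lipschitz to $\R^2$, although its curvature $-\phi''/\phi$ can be unbounded.

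More generally, a map of distortion $C$ from $\X$ into $\ell_2$ gives $\pi_J(\X)\le C\pi_J(\ell_2)$. The proof of (b) shows that $\liminf_J\pi_J(\ell_2)=0$. So Theorem~\ref{thm:upper} applies to every geodesic space with g-convex balls that admits such a map. Its curvature may have either sign, and the constants depend only on $C$.

Finally, part (b) cannot be stated with a universal exponent. The proof is in Appendix~\ref{app:small}.

\begin{theorem}\label{thm:small}
For every integer $q\ge3$ there is a Hadamard space $\X_q$ that does not contain trees and satisfies $\Err_T(\X_q)\ge q^{-2}\,T^{-\log q/\log(q-1)}$ for all $T\ge1$.
\end{theorem}

\section{Discussion}

We have shown that acceleration in a Hadamard space needs no linear structure, no tangent spaces and no lower curvature bound. What it needs is that a path's past says something about its future at most scales. This fails exactly when the space contains trees, and then even the constant of the proximal point method cannot be improved.

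The results have limits. The quantity $\Err_T$ is a supremum over all radii, so Theorem~\ref{thm:main}(a) is consistent with acceleration on a fixed ball of bounded curvature. On such a ball, the methods cited in the introduction have a better exponent than ours. Our predictor comes from an existence proof and our constants are very large, so \textsc{Leap} is not a practical method. Our lower bound concerns proximal queries or, on a manifold, gradient queries to Moreau envelopes. We do not claim it for functions whose gradient is $L$-Lipschitz under parallel transport.

Two questions remain. The first is to determine the best exponent $\delta$ of a given space from its geometry, and in particular to characterize the spaces with rate $1/T^2$. The second is whether Theorem~\ref{thm:main}(b) holds for deterministic algorithms.

\appendix

\section{Proof of Lemma~\ref{lem:ppa}}\label{app:ppa}
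\begin{proof}
Scale $f$ so that $L=1$, and let $x^*\in B(x_0,R)$ be a minimizer. Put $g_t=f(x_t)-f(x^*)$ and $D_t=d(x_t,x^*)$. Fix $1\le t\le T$ and let $r=D_{t-1}-D_t$, so that $|r|\le d(x_{t-1},x_t)$. Taking $z=x^*$ and $z=x_{t-1}$ in \eqref{eq:prox} gives
\[
g_t\le\tfrac12\big(D_{t-1}^2-D_t^2-r^2\big)=rD_t,\qquad g_{t-1}\ge g_t+r^2.
\]
Define
\[
V_t=\frac{t\,g_t}{2T-t}+\frac{(T-t)D_t^2}{(2T-t)^2},
\]
where the first term is omitted at $t=0$. Write $k=2T-t$, $b=D_t/k$ and $e=D_{t-1}/(k+1)-b$. Then $r=b+(k+1)e$, and the two inequalities give
\[
V_{t-1}-V_t\ge(T-t+1)(b+e)^2-(T-t)b^2+\frac{(t-1)r^2-2Trb}{k+1}=\big[T-t+1+(t-1)(k+1)\big]e^2\ge0.
\]
Hence $g_T=V_T\le V_0\le R^2/(4T)$.
\end{proof}

\section{Proof of Lemma~\ref{lem:predictor}}\label{app:predictor}
\begin{proof}
Given a window $I=[a,b]$ and a past $z_0,\dots,z_a$, a \emph{forecast} is a function $g:B(z_a,|I|h)\to[0,2|I|h]$ with $g(x)+g(x')\ge d(x,x')$ for all $x,x'$. The constant $|I|h$ is an example. A \emph{strategy} assigns a forecast $g_I$ to each window and past. The strategies form a convex set, which is compact in the product topology. The loss of a strategy on an $h$-path is $\sum_Ig_I(z_b)$. It is a continuous affine function of the strategy.

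For a finitely supported random $h$-path, take $g_I(x)=\E[d(x,z_b)\mid z_0,\dots,z_a]$ on pasts of positive probability, and the constant forecast on the others. This strategy has expected loss at most $\pi_J(\X)Jnh$. By the minimax theorem, for each finite set of $h$-paths some strategy has loss at most $\pi_J(\X)Jnh$ on all of them. By compactness, one strategy achieves this on every $h$-path.

For this strategy choose $y_I$ with $g_I(y_I)\le\inf g_I+10^{-8}|I|h$. Then
\[
d(y_I,z_b)\le g_I(y_I)+g_I(z_b)\le2g_I(z_b)+10^{-8}|I|h.
\]
Summing over $I$ proves the lemma.
\end{proof}

\section{Proof of Lemma~\ref{lem:profile}}\label{app:profile}
\begin{proof}
The set $\Prof$ is closed under finite pointwise limits, under multiplication by positive constants, and under substitutions $i\mapsto a+ki$ of the index, for integers $a$ and $k\ge1$. Pointwise bounded sequences in $\Prof$ have convergent subsequences. In every element of $\Prof$, the array $u$ satisfies the triangle inequality, $v\le u$, and $v(i,j)$ is nonincreasing in $i$.

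Call an element \emph{straight} on an interval if $u(i,j)=j-i$ there. On such an interval,
\begin{equation}\label{eq:slopes}
v(i,i+1)\le v(i,i+k)/k.
\end{equation}
Indeed, in the approximating chains (H1) places $z_{i+1}$ within $o(h)$ of the point at fraction $1/k$ from $z_i$ to $z_{i+k}$. The function $d_2(\cdot,\Y_i)$ is g-convex and $1$-Lipschitz, and it vanishes at $z_i$.

\emph{Step 1: straight profiles.} This step is a pigeonhole argument over scales, as in \citet{matousek1999}. Choose $c>0$ such that $\sup_N\pi_J(\X^N)>2c$ for all large $J$. Take a random $h$-path in some $\X^N$ that witnesses this, with its natural filtration. For every $\F_a$-measurable $y$ we have $\E\,d(z_b,z_b^{(a)})\le2\,\E\,d(z_b,y)\le2d_2(z_b,y)$. Now pass to a uniformly random coordinate, whose index is independent of the path and is included in every $\F_i$. This gives a chain in $\X$ and divides all $d_2$-distances by $\sqrt N$. Its profile in the unit $h/\sqrt N$ satisfies
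\[
u(i,j)\le j-i,\qquad\sum_{I=[a,b]}v(a,b)\ge cJn.
\]

Fix $m=2^k$. For $1\le j\le J-k$ and a window $W=[a,a+m2^j]$, let $(u_W,v_W)\in\Prof$ be obtained by substituting $i\mapsto a+2^ji$ and dividing by $2^j$. Put
\[
U_W=\frac1m\sum_{i=0}^{m-1}u_W(i,i+1)^2-\Big(\frac{u_W(0,m)}m\Big)^2\ge0,\qquad V_W=\frac1m\sum_{i=0}^{m-1}v_W(i,i+1)\in[0,1].
\]
Let $e_j\in[0,1]$ be the average of $u(a,b)^2/(b-a)^2$ over the windows of length $2^j$. For fixed $j$, the average of $U_W$ is $e_j-e_{j+k}$. Choose $j$ and then $W$ uniformly at random. For large $J$ we get $\E U_W\le k/(J-k)$ and $\E V_W\ge c-k/J$, so $\Pr(V_W\ge c/2)\ge c/4$. Hence some $W$ has $V_W\ge c/2$ and $U_W\le4k/(c(J-k))$.

Let $J\to\infty$ and take a limit of these profiles. In the limit $U_W=0$. This forces $u(i,j)=\lambda(j-i)$ on $[0,m]$ for some $\lambda$, and $c/2\le\lambda\le1$. Dividing by $\lambda$ gives an element of $\Prof$ that is straight on $[0,m]$ and has $\frac1m\sum_{i=0}^{m-1}v(i,i+1)\ge c/2$.

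\emph{Step 2: linear profiles.} For any $m$, let $\alpha_m$ be the supremum of $\frac1m\sum_{i=0}^{m-1}v(i,i+1)$ over the elements of $\Prof$ that are straight on $[0,m]$. By Step 1, $\alpha=\limsup_m\alpha_m$ is positive. Take such elements, along a sequence $m\to\infty$, whose averages tend to $\alpha$.

Fix $k\ge1$. Restricting to a residue class modulo $k$ and dividing by $k$ gives an element that is straight on an interval of length $m/k+O(1)$. So the average of $v(i,i+k)/k$ over $0\le i\le m-k$ is at most $\alpha+o(1)$. The differences $v(i,i+k)/k-v(i,i+1)$ are nonnegative by \eqref{eq:slopes}, and so their average tends to $0$. Also $v(i,i+1)\ge\alpha/2$ for at least a fraction $\alpha/2-o(1)$ of the indices.

Consequently, for each $K$ and all large $m$ in the sequence, there is $i_0\in[K,m-2K]$ such that $v(i_0,i_0+1)\ge\alpha/2$ and these differences are at most $1/K$ for all $|i-i_0|\le K$ and $k\le K$. Shift $i_0$ to $0$ and take a limit as $K\to\infty$. We obtain an element of $\Prof$ that is straight on $\mathbb Z$ and has $v(i,j)=\beta_i(j-i)$, with $\beta_i\le1$ and $\beta_0\ge\alpha/2$.

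Since $v$ is nonincreasing in $i$, we have $\beta_i(j-i)\ge\beta_{i+1}(j-i-1)$ for all $j>i$. Letting $j\to\infty$ gives $\beta_i\ge\beta_{i+1}$. So $\beta_i$ converges to some $\beta\in[\alpha/2,1]$ as $i\to-\infty$. Shifting the index towards $-\infty$ and taking a final limit completes the proof.
\end{proof}

\section{Proof of Lemma~\ref{lem:monotone}}\label{app:monotone}
\begin{proof}
Fix an integer $K>2/\eta^2$. Take a chain $x_0,\dots,x_{Km+1}$ from Definition~\ref{def:straight}, with filtration $(\mathcal G_t)$, and rescale so that $h=1/K$. In this proof, $o(1)$ refers to the tolerance in \eqref{eq:straight} tending to $0$, and is uniform in $\varphi$. Put $z_i=x_{Ki}$ and $\F_i=\mathcal G_{Ki}$. Let $G$ be the event in (a). By Markov's inequality, $\Pr(G)=1-o(1)$.

For (b), let $t_0=Ki$ and $\xi_t=\varphi(x_{t+1})-\varphi(x_t)$ for $t_0\le t\le t_0+K$. We use three estimates. First, $\E|\xi_t|\le1/K+o(1)$. Second, by (H1), $x_{t+1}$ is within $d_2$-distance $o(1)$ of the midpoint of $x_t$ and $x_{t+2}$, so $\E(\xi_t-\xi_{t+1})_+=o(1)$. Third, (H5) on the atoms of $\mathcal G_t$ gives
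\[
\E[1_A\,\xi_t]\ge-\E\,d(x_t,P_tx_{t+1})\ge-o(1)\qquad\text{for all }A\in\mathcal G_t.
\]
Let $t<t_0+K$ and $A=\{\xi_t<0\}\in\mathcal G_{t+1}$. The third estimate at time $t+1$, followed by the second, gives
\[
\E(-\xi_t)_+\le\E[1_A(\xi_{t+1}-\xi_t)]+o(1)\le\E[\xi_{t+1}-\xi_t]+o(1).
\]
The right side telescopes, so the first estimate gives
\[
\E\big(\varphi(z_i)-\varphi(z_{i+1})\big)_+\le\E[\xi_{t_0+K}-\xi_{t_0}]+o(1)\le2/K+o(1).
\]
This is at most $\eta^2$ when the tolerance is small. Markov's inequality proves (b).
\end{proof}

\section{Proof of Lemma~\ref{lem:hard}}\label{app:hard}
\begin{proof}
\emph{The pieces.} For $0\le i\le m$ let $i^+=\min(i+2,m)$, and let $\gamma_i:[0,i^+]\to B$ be the geodesic from $z_0$ to $z_{i^+}$. By (H2), $d(\gamma_i(t),\gamma(t))=o(1)$. Let $\psi_i(t)=\psi(t)-(t-i)^2/(2m^2)$. This is the tangent line of $\psi$ at $i$, and its slope lies in $[-1,0]$. For $x\in B$ define
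\[
g_i(x)=\min_{0\le t\le i^+}\Big\{\psi_i(t)+\frac\Lambda2d(x,\gamma_i(t))^2\Big\}.
\]
This function is continuous and $\F_{i^+}$-measurable. It is g-convex, since by (H2) the bracket is jointly convex in $(x,t)$.

Write $s=s(x)$. For any $1$-Lipschitz function $\chi$ on $[0,m]$, inequality \eqref{eq:pyth} gives
\begin{equation}\label{eq:pin}
\chi(t)+\frac\Lambda2d(x,\gamma(t))^2\ge\chi(s)+\frac\Lambda2d(x,\gamma(s))^2-\frac1{2\Lambda\nu^2}.
\end{equation}
We use this with $\chi=\psi_i$ to bound $g_i$ from below, and we take $t=s$ to bound it from above. For small $\eta$ this gives
\begin{equation}\label{eq:piece}
\Big|g_i(x)-F(x,s)+\frac{(s-i)^2}{2m^2}\Big|\le\frac1{m^3}\qquad\text{whenever }s\le i^+.
\end{equation}

\emph{Gluing.} The sets $O_i=\{x\in B:i-\frac14<s(x)<i+\frac54\}$, for $0\le i<m$, form an open cover of $B$. Define
\[
f_\omega=\max(g_i,g_{i+1})\quad\text{on }O_i.
\]
Only consecutive sets meet. On $O_{i-1}\cap O_i$ we have $|s-i|<\frac14$, so \eqref{eq:piece} gives $g_i-g_{i\pm1}\ge\frac1{4m^2}-\frac2{m^3}>0$. Both definitions therefore equal $g_i$ there. So $f_\omega$ is well defined and continuous. Along any geodesic in $B$ it is locally convex, and hence convex.

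\emph{Property (i).} Choose $i$ with $s\in[i,i+1]$. One of $i,i+1$ is within $\frac12$ of $s$, so \eqref{eq:piece} gives
\[
F(x,s)-\frac1{8m^2}-\frac1{m^3}\le f_\omega(x)\le F(x,s)+\frac1{m^3}.
\]
By \eqref{eq:pin} with $\chi=\psi$, we also have $F(x,s)\le F(x,t)+m^{-3}$ for all $t$. This proves (i).

\emph{Property (ii).} Let $s=s_\omega(x)\le j-3$ and $i=\lfloor s\rfloor$. The pieces $g_i$ and $g_{i+1}$ are $\F_j$-measurable, so they are the same for $\omega$ and $\omega'$. The geodesics $\gamma_\omega$ and $\gamma_{\omega'}$ both start at $z_0$ and are within $o(1)$ of $z_j$ at time $j$. By (H2) they are within $o(1)$ of each other on $[0,j]$. So \eqref{eq:pyth} shows that the convex function $t\mapsto d(x,\gamma_{\omega'}(t))^2$ is larger at $s+\frac14$ than at $s$. The same holds at $s-\frac14$ when this number is nonnegative. Hence $|s_{\omega'}(x)-s|<\frac14$. Thus $x$ lies in the open set $O_i(\omega)\cap O_i(\omega')$, on which $f_\omega=f_{\omega'}$.
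\end{proof}

\section{Proof of Theorem~\ref{thm:small}}\label{app:small}
\begin{proof}
Let $A\subset[0,1)$ be the set of numbers with a finite base-$q$ expansion that does not use the digit $q-1$. Consider the pairs $(t,\chi)$, where $t\in[0,1]$ is a height and $\chi:A\cap[0,t)\to\{0,1,2,\dots\}$ is a labeling with finite support. The \emph{meeting height} of $(t,\chi)$ and $(t',\chi')$ is the largest $t''\le\min(t,t')$ below which the labels agree. Their distance is $t+t'-2t''$. This is a metric tree that branches exactly at the heights in $A$. Its completion $\X_q$ adds only leaves, and is a Hadamard space.

\emph{$\X_q$ does not contain trees.} Every subinterval of $[0,1]$ of length $\ell$ contains a $q$-adic interval of length at least $\ell/(2q)$. The interior of the last of its $q$ equal parts misses $A$. The height is monotone on at least half of any geodesic. So every geodesic has an open arc without branch points that makes up at least a fraction $1/(4q^2)$ of its length.

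Suppose $\X_q$ contains trees. As in the proof of Theorem~\ref{thm:main}(a), it then has straight martingales. Apply Lemma~\ref{lem:monotone} with $m=40q^2$. For $1\le i<m$, choose as a function of $(z_{i-1},z_i)$ a point $y_i\in B$ that extends the geodesic from $z_{i-1}$ to $z_i$ by length $2$. Put $y_i=z_0$ if there is none. On $G$, some arc $\gamma([i-2,i+3])$ has no branch point. For small $\eta$ the points $z_{i-1}$ and $z_i$ lie on this arc. Then so does $y_i$, and $s(y_i)=i+2+o(1)$. By \eqref{eq:blind} we get $1-\eta\le\Pr(G)\le m\eta$, which is false for small $\eta$.

\emph{The lower bound.} Let $k$ be the least integer with $(q-1)^k>T$. Let $a_1<a_2<\cdots$ be the $(q-1)^k$ elements of $A$ with at most $k$ digits. They are at least $q^{-k}$ apart, and at most $1-1/q$. Draw the labels $\chi(a_j)$ independently and uniformly from $\{1,\dots,M\}$, and set all other labels to $0$. Let $x^*=(1,\chi)$ and $f=q^{-k}d(\cdot,x^*)$. Take $L=R=1$ and let $x_0$ be the root. The proximal map moves a point a distance $q^{-k}$ towards $x^*$, or to $x^*$ if that is closer.

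Say that a point \emph{passes} $a_j$ if its meeting height with $x^*$ exceeds $a_j$. A point chosen as a function of $\chi(a_1),\dots,\chi(a_{j-1})$ passes $a_j$ with probability at most $1/M$. If a query does not pass $a_j$, then its proximal point does not pass $a_{j+1}$, and the answer can be computed from $\chi(a_1),\dots,\chi(a_j)$. By induction, with probability at least $1-(T+1)/M$ the output after $T$ queries does not pass $a_{T+1}$. Its error is then at least $q^{-k-1}$. Let $M\to\infty$. Since $(q-1)^{k-1}\le T$, we obtain
\[
\Err_T(\X_q)\ge q^{-k-1}\ge q^{-2}\,T^{-\log q/\log(q-1)}.\qedhere
\]
\end{proof}

\end{document}
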